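\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\qed}{\hfill $\blacksquare$\bigskip}
\newcommand{\bew}{\noindent{\em Proof }}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\var}{\mathrm{var}}

\title{Model sets and tilings at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that short-range forces can maintain quasicrystalline order at
positive temperature. In every dimension $d\geq 2$ we construct a
nearest-neighbour lattice model in which each translation-invariant Gibbs
state at low temperature consists of an aperiodic self-similar tiling with
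sparse defects. The tiles of each type occupy a model set, there are
infinitely many Bragg peaks, and no pure phase is periodic. These properties
survive all sufficiently small perturbations of the interaction of any given
finite range.
\end{abstract}

\section{Introduction}

The mathematical description of a quasicrystal begins with a point-set or a
tiling, which is meant to record where the atoms sit in equilibrium. The most
highly ordered aperiodic sets in the hierarchy of Lagarias \cite{Lagarias} are
the model sets, and Kellendonk and Lawson \cite{KL} studied how these sets,
and tilings, are assembled from their finite patterns. Behind such work lies a
physical hypothesis: that forces which see only small patterns can impose
aperiodic order on a whole solid. We prove here that they can do so at
positive temperature, already in the plane, and for an open set of
interactions.

At zero temperature the matter has long been understood. One takes an
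aperiodic set of tiles and charges a unit of energy for each mismatch
\cite{Radin}. The overlapping clusters of Steinhardt and Jeong \cite{SJ},
which are compared in \cite{KL} with the product in a tiling semigroup, work
similarly. Whether a finite-range interaction can force aperiodic order at
positive temperature is a problem going back to the 1980s; see
\cite{Radin,Mi99,vE}. There are two obstacles. In the classical tile sets,
information about large scales travels along single lines, so that a bounded
number of defects can corrupt it. Secondly, thermal fluctuations give each
pattern a small free energy of its own. A few defects may alter the tiling in
a very large region, and the free energy gained there may exceed their cost.

Non-periodic Gibbs states are known for interactions of infinite range
\cite{vEM}, which in three dimensions may decay very fast \cite{vEMZ}.
Mi\c{e}kisz \cite{Mi97} found a finite-range model whose aperiodic ground
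state withstands small changes of its two-body interaction, and isolated the
`strict boundary condition' responsible for this. Durand, Romashchenko and
Shen \cite{DRS} built aperiodic tilings which can be repaired when holes are
punched in them independently at random. Closest to our result are the models
which come from noisy cellular automata, whose histories are Gibbs states. The
automaton of G\'acs \cite{Gacs} gives hierarchical states in two dimensions in
this way, and Taati has announced a four-dimensional model with
quasicrystalline phases. Such arguments exhibit particular states, and they
use a causal structure which a general perturbation of the interaction
destroys. As far as we know, there has been no example, in any dimension, of
an open set of finite-range interactions which force aperiodic order at
positive temperature.

Our main result is Theorem~\ref{main}. For each $d\geq 2$ it provides a finite
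set of cubic tiles with the following property. Let the energy be the number
of mismatches, plus any small translation-invariant term of finite range. Then
at all low temperatures, {\em every} translation-invariant Gibbs state is a
mixture of non-periodic Gibbs states, in each of which the most probable
positions of the tiles form model sets.

The tiles are designed to remove the two obstacles. They simulate themselves
with redundancy, an idea which we take from \cite{Gacs,DRS}, and this makes it
possible to fill in holes of any size. The new ingredient is
Proposition~\ref{energy}, a strong form of the strict boundary condition:
every local energy whatsoever equals a constant plus an energy carried by the
defects. We obtain it by masking the simulated information, rather as one
protects a circuit against probing \cite{ISW}. It allows us to sum out the
defects one scale at a time, in the manner of Fr\"ohlich and Spencer
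\cite{FS}, without producing any dangerous term.

Section~2 fixes terminology. Section~3 is combinatorial and contains the
construction of the tiles. Section~4 treats their Gibbs states.

\section{Background}

We collect here the definitions and standard facts which will be needed.
Throughout, $d\geq 2$ is fixed.

\subsection{Tiles and defects}

Distances in $\Z^d$ are taken in the maximum norm, and $B(u,r)$ is the closed
ball. Two sites are {\em adjacent} if they differ by $\pm e_i$ for some $i$.

A {\em tile set} is a finite set $\Sigma$ in which each element $t$ has $2d$
colours $\col_{\pm i}(t)$. A {\em pattern} is a function $x$ from a subset of
$\Z^d$ to $\Sigma$, and a {\em configuration} is a pattern defined everywhere.
The sites $u$ and $u+e_i$ {\em match} if
$\col_{+i}(x(u))=\col_{-i}(x(u+e_i))$. A pattern is {\em valid} if all its
adjacent sites match, and a {\em tiling} is a valid configuration. A {\em
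defect} is a site which fails to match one of its neighbours. We write $E(x)$
for the set of defects of $x$.

Translations act by $(\tau_ux)(v)=x(u+v)$. A real function of configurations
has {\em radius} $r$ if it depends only on the sites in $B(0,r)$, and is {\em
local} if it has some radius. Its supremum norm is written $\|f\|$.
Configurations with periods $P\Z^d$ are identified with patterns on the torus
$\Lambda_P=(\Z/P\Z)^d$, and their defects are counted on the torus.

\subsection{Gibbs states}

A local function $h$ defines the formal energy $\sum_u h(\tau_ux)$. Every
translation-invariant interaction of finite range has this form. The number of
mismatches corresponds to
$$h_0(x)=\tfrac12\,\#\{\mbox{neighbours of $0$ which do not match it}\}.$$

A {\em Gibbs state} for $h$ at inverse temperature $\beta$ is a probability
measure on configurations under which, given the tiles outside a finite set,
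the fillings of that set have probabilities proportional to
$e^{-\beta\cdot\mathrm{energy}}$. We use the following facts, for which see
\cite{Georgii}. Translation-invariant Gibbs states exist. Changing finitely
many tiles takes null sets to null sets. A measurable map which is unaffected
by such changes is called a {\em tail map}. The conditional measures of a
Gibbs state with respect to a tail map are almost surely Gibbs states. A tail
map is almost surely constant in an extremal Gibbs state, or {\em pure phase}.

Let $\nu_P$ be the probability measure on $P$-periodic configurations with
weights proportional to $\exp(-\beta\sum_{u\in\Lambda_P}h(\tau_ux))$.

\begin{lemma}\label{transfer}
If $\mu$ is a translation-invariant Gibbs state and $f$ is local, then
$$\mu(f)\leq\liminf_{P\to\infty}P^{-d}\log
\nu_P\Big(\exp\sum_{u\in\Lambda_P}f\circ\tau_u\Big).$$
\end{lemma}
\bew Let $x$ have law $\mu$, and let $\hat x$ be the periodic extension of its
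restriction to $[0,P)^d$. Boundary conditions affect the energy of this cube
by $O(P^{d-1})$. Hence the law of $\hat x$ is at most $e^{O(P^{d-1})}\nu_P$.
The mean of $\sum_u f(\tau_u\hat x)$ is $P^d\mu(f)+O(P^{d-1})$. Now apply
Jensen's inequality.\qed

The {\em diffraction measure} of a tile $t$ in an invariant state $\mu$ is the
spectral measure, on $\RR^d/\Z^d$, of the indicator function of $\{x(0)=t\}$.
For ergodic $\mu$ this is almost surely the diffraction of the point-set
$x^{-1}(t)$. Its atoms are the {\em Bragg peaks}.

\subsection{Model sets}

Only one kind of cut-and-projection scheme will occur. For an integer $N\geq2$
the internal space is the compact group $H=\varprojlim(\Z/N^j\Z)^d$, and the
lattice is $\Z^d$, embedded diagonally in $\RR^d\times H$. Both projections
are injective on the lattice, and its image in $H$ is dense. If $K\subseteq H$
is non-empty, is the closure of its interior, and has a boundary of Haar
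measure zero, then $\{u\in\Z^d:u\in K\}$ is a {\em regular model set}. Such
sets satisfy the conditions (i)--(iv) of \cite[Section~3.4]{KL}; see
\cite{BMS} for other examples.

\section{Tilings}

In this section we construct the tile set and prove the two properties on
which everything else depends, Propositions~\ref{repair} and~\ref{energy}. A
large block of tiles will behave like a single tile, its parent. The block
consists of many copies of one circuit, each of which holds a complete
description of the parent.

\subsection{The tiles}

Give the edge from $u$ to $u+e_i$ the {\em class} $(u\bmod 4,\,i)$. A {\em
window} is a translate of $\{0,1\}^d$, and its edges are those with at least
one endpoint in it. The edges of a window have distinct classes. Put
$J=2^{d4^d}$, and index the binary digits of the integers in $[0,J)$ by the
classes.

Let $s=2^n$, where $n$ will be large, and put $N=sJ$. An {\em address} is an
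element of $(\Z/N\Z)^d$, written $p+sq$ with $p\in[0,s)^d$ and $q\in[0,J)^d$.
Thus the {\em block} $[0,N)^d$ is divided into $J^d$ {\em cells}; $q$ names
the cell and $p$ is the {\em position} within it. The {\em mask} of the edge
from $p+sq$ to $p+sq+e_i$ is the sum modulo $2$ of those digits of
$q_1,\ldots,q_d$ which are indexed by the class of the edge.

A {\em label} is a triple $(p,R,j)$, where $p$ is a position, $j\in[0,s)$ and
$$R\subseteq[0,J)^d\times\{0,1\}^{2d}\times\{0,1\}.$$
Labels are written as binary strings of length $(d+1)n+O(1)$, which we may
assume to be less than $s$. The $j$th bit of a label $b$ is $b[j]$, taken to
be $0$ if $j$ is too large.

A {\em symbol} is a quadruple $t=(q,a,b,y)$ in which $q\in[0,J)^d$, both
$a=(p,R,j)$ and $b$ are labels, and $y=(y_{\pm i})\in\{0,1\}^{2d}$. Its
address is $c=p+sq$. One should think of $a$ as its own label, of $b$ as the
label of its parent, and of $y$ as bits on the incident edges. Its colours are
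$$\col_{+i}(t)=(c+e_i,\,y_{+i},\,b),\qquad\col_{-i}(t)=(c,\,y_{-i},\,b),$$
except that $b$ is replaced by zeros in $\col_{+i}$ when $p_i=s-1$, and in
$\col_{-i}$ when $p_i=0$. Consider the conditions
\begin{description}
\item[{\rm (T1)}] $(q,y,b[j])\in R$.
\item[{\rm (T2)}] If $a$ and $b$ have the same position then $a=b$.
\end{description}

We build a Boolean circuit which checks (T1) and (T2) for a symbol $t$. Each
wire carries a {\em signal}, that is, a Boolean function of $t$. A signal is
{\em static} if it does not depend on $y$, and {\em dynamic} if it depends
only on $y$. There is one {\em source} for each bit of $t$, and the rest of
the circuit has four parts.
\begin{itemize}
\item The first part uses static signals only. It computes the truth value of
(T2), the bits of the colours other than the $y_{\pm i}$, and, for each
$\eta\in\{0,1\}^{2d}$, the truth value $\phi_\eta$ of
$(q,\eta,b[j])\notin R$.
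\item The {\em decoder} computes from $y$ the truth values $\chi_\eta$ of the
equations $y=\eta$.
\item One {\em test} requires (T2) to be true, and for each $\eta$ a test
forbids $\phi_\eta=\chi_\eta=1$. So all tests are passed exactly when (T1) and
(T2) hold.
\item For each of the $2d$ faces of a cube, wires lead to an {\em inner port}
for each bit of $t$, and to an {\em outer port} for each bit of the colour of
$t$ on that face.
\end{itemize}
Using negation, conjunction and branching, we may take all nodes to have
degree at most three. Their number is bounded by a polynomial in $n$.

Draw this circuit in the cell $[0,s)^d$, with sites as nodes and with
edge-disjoint lattice paths as wires. Wires may cross at right angles. Each
port lies on its face, and corresponding ports on opposite faces lie opposite
one another. We require the following.
\begin{description}
\item[{\rm (D1)}] When the drawing is repeated periodically, the edges of a
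window meet at most one wire, or the two wires of a crossing, or the wires of
one node, or the wires of two facing ports.
\item[{\rm (D2)}] A dynamic wire which crosses a static wire carries a single
bit of $y$.
\item[{\rm (D3)}] No wire comes within distance $3$ of a corner of the cell.
\end{description}
To arrange this, draw the decoder in a small cube, with its inputs and the
tests on the $\chi_\eta$ on the boundary. Place this cube and the other nodes
well apart near the centre of the cell, and lead each remaining wire around
them along well-spaced lattice lines reserved for it. The room needed is
polynomial in $n$, and so is available when $s=2^n$ is large. Fix such an $n$
and such a drawing.

We now read off a label $\ell(p)=(p,R_p,j_p)$ for each position $p$. If $p$ is
the source for the $j$th bit of the label $a$, put $j_p=j$; otherwise put
$j_p=0$. Let $R_p$ consist of the triples $(q,y,\xi)$ for which the bits $y$,
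after the masks of the edges at $p+sq$ have been subtracted, obey the drawing.
This means:
\begin{itemize}
\item a wire passing through $p$ has the same bit on both its edges, and a
gate or test at $p$ is satisfied;
\item a source for a bit of $a$ emits $\xi$, while the other sources are
unconstrained;
\item at an open port, the edge leaving the cell repeats the bit on the wire;
\item every other edge has the bit $0$.
\end{itemize}
Here the outer ports of a face are {\em open} if that face of the cell $q$
lies on the boundary of the block, and the inner ports are open if it does
not. The last condition on a symbol is
\begin{description}
\item[{\rm (T3)}] $a=\ell(p)$.
\end{description}
Our tile set $\Sigma$ consists of the symbols satisfying (T1), (T2) and (T3).
It is non-empty: take the address $0$, put $a=b=\ell(0)$, and let $y$ consist
of the masks.\\

\noindent
{\bf Remark} The circuit does not check (T3), and so the definition is not
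circular. We shall see that (T2) and (T3) for the tiles of a cell imply (T3)
for their parent.

\subsection{The substitution}

For $t=(q,a,b,y)\in\Sigma$ define a pattern $\sigma(t)$ on the block as
follows. Run the circuit on $t$ in every cell, and add the masks to the
resulting bits on the edges. At the address $p'+sq'$ place the symbol
$(q',\ell(p'),a,y')$, where $y'$ lists the bits on the incident edges. This
symbol satisfies (T1) because $t$ passes the tests, and it satisfies (T2)
because $t$ satisfies (T3). So it is a tile.

Clearly $\sigma(t)$ is valid, and any one of its cells determines $t$. Two
adjacent blocks $\sigma(t)$ and $\sigma(t')$ match when $t$ and $t'$ do. Thus
$\sigma$ takes valid patterns to valid patterns. We call $\sigma^j(t)$ a {\em
supertile of level $j$}, with {\em parent} $t$.

\begin{lemma}\label{decode}
Let $x$ be a valid pattern on a connected set $D$. Its addresses determine a
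division of $\Z^d$ into blocks and cells. Each cell contained in $D$ carries
the corresponding cell of $\sigma(t)$ for a unique $t\in\Sigma$. If two such
cells are adjacent, their parents are equal when they lie in the same block,
and match otherwise.
\end{lemma}
\bew The colours show that the address of $x(u)$ differs from $u$ by a
constant, which gives the division. They also show that the label $b$ is
constant on a cell contained in $D$. One site of that cell has the same
position as $b$. By (T2) and (T3) at that site, $b$ is one of the labels
$\ell(p)$.

By (T1) and (T3), the unmasked bits in the cell form a run of the circuit. Let
$t$ be the symbol emitted by the sources. Its own label is $b$, so it
satisfies (T3). It passes the tests, so it satisfies (T1) and (T2). Hence
$t\in\Sigma$, and the cell is a cell of $\sigma(t)$. The last assertion
follows by comparing the bits at the open ports.\qed

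\begin{lemma}\label{super}
\begin{description}
\item[{\rm (i)}] Let $x$ be valid on a box. For each $j$ there is a grid of
cubes of side $N^j$ such that those inside the box carry supertiles of level
$j$, and their parents form a valid pattern.
\item[{\rm (ii)}] If a supertile of level $j$ occurs inside an array of
supertiles of level $j$, then it is aligned with the array.
\end{description}
\end{lemma}
\bew For (i), apply Lemma~\ref{decode} $j$ times. In (ii), the addresses show
that the blocks are aligned. Since $\sigma$ is injective we may replace blocks
by their parents and use induction.\qed

\begin{proposition}\label{model}
Tilings exist, and none has a non-zero period. There is exactly one
translation-invariant probability measure $m$ on the set of tilings, and the
resulting system is isomorphic to the action of $\Z^d$ on $H$. For $m$-almost
every $\T$, each non-empty set $\T^{-1}(t)$ is a regular model set.
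\end{proposition}
\bew Supertiles are valid and arbitrarily large, so tilings exist by
compactness. By Lemma~\ref{super}, a tiling $\T$ splits uniquely into
supertiles of each level. The places of the origin in these supertiles define
a point $\theta(\T)\in H$, and $\theta(\tau_u\T)=\theta(\T)+u$. Hence $\T$ has
no period.

The digits $\theta_0,\theta_1,\ldots\in[0,N)^d$ of $\theta(\T)$ are the
addresses of $\T(0)$ and of its successive ancestors. If $\theta_j=0$ then, by
(D3), the $j$th ancestor is determined by $\theta_{j+1}$. So $\T(0)$ is
determined by $\theta_0,\ldots,\theta_{j+1}$. The set $O\subseteq H$ of points
having a zero digit is open and of full measure, and we have found a locally
constant function $\kappa\colon O\to\Sigma$ with
$\T(u)=\kappa(\theta(\T)+u)$ whenever $\theta(\T)+u\in O$.

Under any invariant measure $\theta$ has the Haar distribution, so that almost
surely this formula holds for every $u$. This gives the assertions about $m$.
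Finally, let $K_t$ be the closure of the open set $\kappa^{-1}(t)$. Then
$K_t\cap O=\kappa^{-1}(t)$, and the boundary of $K_t$ misses $O$. Hence
$\T^{-1}(t)$ is the model set with acceptance domain $K_t-\theta(\T)$.\qed

\subsection{Empires}

The empire of a pattern consists of the tiles whose presence it forces. We
show that a sufficiently thick valid shell can be filled in, once its inner
layers have been discarded, and that its empire contains the whole of the
hole. Put $C_1=30N^2$.

\begin{proposition}\label{repair}
Let $u\in\Z^d$ and let $r\geq1$ be an integer.
\begin{description}
\item[{\rm (i)}] If all defects of $x$ in $B(u,C_1r)$ lie in $B(u,r)$, then
there is a configuration $x'$, equal to $x$ outside $B(u,C_1r)$, with
$E(x')=E(x)\setminus B(u,r)$.
\item[{\rm (ii)}] If $x$ and $x'$ agree outside $B(u,r)$ and have no defects
in $B(u,C_1r)$, then $x=x'$.
\item[{\rm (iii)}] The configurations without defects in $B(u,C_1r)$ have
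$O(r^d)$ different restrictions to $B(u,r)$.
\end{description}
\end{proposition}
\bew Put $A=B(u,r)$ and $B=B(u,C_1r)$. Choose $j$ with
$2r+1\leq N^j<N(2r+1)$. Then $C_1r\geq10N^{j+1}$.

(i) We apply Lemma~\ref{decode} repeatedly to $x$ on $B\setminus A$. Once the
grid of level $i\leq j$ has been found, let $B_i$ be the set of its cubes
contained in $B$, and $A_i$ the set of those which meet $A$. The cubes in
$B_i\setminus A_i$ carry supertiles whose parents form a valid pattern. Its
domain is a box with an interior box removed, which is connected since
$d\geq2$. The lemma therefore gives the grid of level $i+1$ and the same
assertion for it.

At level $j$ the hole $A_j$ has sides at most $2$. The cells of the pattern of
parents which meet $A_j$ thus form a box with sides at most $2$; call the
other cells intact. In a given block, each intact cell lies in a layer
$q_i=\mathrm{const}$ consisting of intact cells. There are such layers in
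every direction, because $J\geq3$, and layers in different directions
intersect. Hence the intact cells of a block form a connected set. In the same
way, two adjacent blocks contain a pair of adjacent intact cells.

By Lemma~\ref{decode}, each block contained in $B_j$ therefore has a single
parent, and these parents form a valid pattern. Applying $\sigma^{j+1}$ to it
gives a valid pattern $z$, defined on a box containing $B(u,9N^{j+1})$. It
agrees with $x$ over all intact cells, and so outside $B(u,N^{j+1})$. Define
$x'$ by overwriting $x$ with $z$.

(ii) The pattern $z$ depends only on the restriction of $x$ to
$B\setminus A$. If $x$ is valid on all of $B$, then Lemma~\ref{decode} applies
to every cell, and shows that $x$ agrees with $z$. The same is true of $x'$.

(iii) By Lemma~\ref{super}, the ball $A$ is covered by $2^d$ supertiles of
level $j$. This leaves at most $N^{jd}|\Sigma|^{2^d}$ possibilities.\qed

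\subsection{Local energies}

We now come to the purpose of the masks. Let $\F$ be the space of real
functions of valid patterns $w$ on the window $\{0,1\}^d$. Define
$S\colon\F\to\F$ by
$$(Sf)(w)=\sum_{u\in[0,N)^d}f\big(\sigma(w)|_{u+\{0,1\}^d}\big).$$
Then $S^jf$ is the corresponding sum over a supertile of level $j$.

\begin{lemma}\label{nil}
For every $f\in\F$ the function $S^4f$ is constant.
\end{lemma}
\bew Call $f$ {\em $y$-free} if it does not depend on the components $y$ of
the tiles, and {\em $q$-free} if it does not depend on the components $q$. We
use three subspaces of $\F$:
\begin{itemize}
\item $\F_1$ consists of the functions of the position $p$ of the tile $w(0)$;
\item $\F_2$ is spanned by the $y$-free functions and the $q$-free functions;
\item $\F_3$ is spanned by $\F_2$ and the products of a $y$-free function with
a single bit $y_{\pm i}$ of a single tile.
\end{itemize}
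The position of $w(0)$ determines the labels $a$ throughout $w$. So in the
term of $Sf$ indexed by $u$, the components $q$ and $a$ are fixed, the
components $b$ are determined by that position, and each bit is a fixed mask
plus either $0$ or a signal evaluated at a tile of $w$.

{\em Step 1: $S\F\subseteq\F_3$.} By (D1) and (D2) there are four
possibilities for the signals on the edges of a window. If all are static, the
term is $y$-free. If all are dynamic, it is $q$-free. If they are one static
signal and one bit $y_{\pm i}$, it has the form $f_0+f_1y_{\pm i}$ with $f_0$
and $f_1$ both $y$-free. In the remaining case they are $\phi_\eta$ and
$\chi_\eta$ for the same tile. These are never both $1$, so the term has the
form $f_0+f_1\phi_\eta+f_2\chi_\eta$ with $f_0,f_1,f_2\in\F_1$. This lies in
$\F_2$.

{\em Step 2: $S\F_2\subseteq\F_1$.} This is clear for $y$-free functions. Let
$f$ be $q$-free, and write $u=p+sq$. If no coordinate of $p$ lies in
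$[1,s-3]$, the window meets no wire by (D3), and its term lies in $\F_1$.

Otherwise choose $l$, depending on $p$, with $1\leq p_l\leq s-3$. Group
together the $J$ terms obtained by varying $q_l$. No edge of these windows
crosses a face of a cell in direction $l$. Hence their labels $a$ and $b$, and
their unmasked bits, do not depend on $q_l$. The mask of each edge is a
constant plus one digit of $q_l$, and different edges use different digits. So
the masked bits take all possible values equally often, whatever the signals
may be. The sum of the group thus depends only on the labels, and lies in
$\F_1$.

{\em Step 3: $S\F_3\subseteq\F_2$.} In view of Step~2, let $f$ be the product
of a $y$-free function and one bit. Each term of $S f$ is then a function of
the position of $w(0)$ and of at most one signal. That signal is static or
dynamic, so the term is $y$-free or $q$-free.

Finally, $S\F_1$ consists of constants.\qed

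\begin{proposition}\label{energy}
There is an integer $C_2$ with the following property. For each function $f$
of radius $r\geq1$ there are a number $\bar f$ and a function $\tilde f$ of
radius $C_2r$, with $\|\tilde f\|\leq C_2r^d\|f\|$, such that
$$\sum_{u\in\Lambda_P}f(\tau_ux)=\bar fP^d+\sum_{u\in E(x)}\tilde f(\tau_ux)$$
for every $P$ and every $P$-periodic configuration $x$.
\end{proposition}
\bew Translating $f$ does not change the left-hand side, so we may suppose
that $f$ depends only on $[0,2r]^d$. Choose $j$ with $2r\leq N^j<2Nr$, and put
$M=N^{j+4}$. The sum of $f$ over the sites of the first supertile of
$\sigma^j(w)$ is a function of the valid window $w$. By Lemma~\ref{nil}, the
sum over the first supertile of $\sigma^{j+4}(w)$ is therefore independent of
$w$. Call it $\bar fM^d$. Then $|\bar f|\leq\|f\|$.

Say that a cube $v+[0,M)^d$ is {\em deep} in $x$ if $x$ agrees on
$v+[-M,2M)^d$ with the image under $\sigma^{j+4}$ of a valid pattern of $3^d$
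tiles. The numbers $f(\tau_ux)-\bar f$ sum to zero over each deep cube. By
Lemma~\ref{super}(ii) distinct deep cubes are disjoint. By
Lemma~\ref{super}(i) a site $u$ which lies in no deep cube is within $2M$ of a
defect.

Assign each such $u$ to the lexicographically first defect in $B(u,2M)$. Let
$\tilde f(x)$ be the sum of $f(\tau_ux)-\bar f$ over the sites assigned to
$0$. The required identity then holds. The function $\tilde f$ has radius
$4M+1$ and norm at most $2(4M+1)^d\|f\|$.\qed

\section{Equilibrium states}

Fix an integer $r_0\geq1$ and a function $g$ of radius $r_0$ with
\begin{equation}\label{small}
\|g\|\leq(4C_2r_0^d)^{-1}.
\end{equation}
We study the Gibbs states of $h=h_0+g$. Fix an integer
$Q\geq8C_1^2+32C_2$, and put
$$L_k=C_2r_0Q^k,\qquad\rho_k=C_1L_k,\qquad D_k=L_{k+1}/8,\qquad
\epsilon_k=e^{-2^k\beta/5}.$$
Note that $C_1\rho_k\leq D_k$. From now on $C$ denotes a constant which may
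change from line to line. It may depend on $\Sigma$, $Q$ and $r_0$, but not on
$g$, $\beta$, $k$ or $P$. We take $\beta$ large compared with these constants.
In particular, each expression $C\,2^kL_k^{2d+2}\epsilon_k$ is less than $1$
for all $k$ simultaneously.

\subsection{Islands}

We remove defects scale by scale, as in \cite{Gacs,DRS}. A {\em $k$-island} of
a set $E$ of sites is a non-empty subset $I$ of diameter at most $L_k$ whose
distance from $E\setminus I$ exceeds $D_k$. Its {\em anchor} is its
lexicographically first point. Distinct $k$-islands are more than $D_k$ apart.
We call $E$ {\em $k$-reduced} if it has no $j$-islands with $j<k$. These terms
are applied to a configuration through its set of defects. Whenever scale $k$
is considered on a torus, we assume that $P>10L_{k+1}$.

\begin{lemma}\label{sparse}
Let $E$ be a non-empty finite $k$-reduced set. For each $j\leq k$ it can be
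covered by at most $2^{-j}|E|$ balls of radius $L_j/2$. In particular
$|E|\geq2^k$.
\end{lemma}
\bew Let $n_j$ be the greatest size of a subset of $E$ whose points are more
than $L_j/2$ apart. Then $n_j$ balls of radius $L_j/2$ cover $E$, and it is
enough to prove that $n_j\geq2n_{j+1}$ for $j<k$.

For $u\in E$ the set $E\cap B(u,L_j/2)$ is not a $j$-island. So $u$ has a
partner $v\in E$ with $L_j/2<|u-v|\leq L_j/2+D_j$. Take $n_{j+1}$ points more
than $L_{j+1}/2$ apart and adjoin their partners. Points of different pairs
are more than $L_{j+1}/2-L_j-2D_j\geq L_j/2$ apart, as required.\qed

\begin{lemma}\label{count}
Let $V$ be a union of $l$ cubes from a grid of side $L_k$, in $\Z^d$ or in a
torus. Consider the configurations whose defects within distance $\rho_k$ of
$V$ form a $k$-reduced set of $n$ points. They have at most
$e^{C(n+(k+1)l)}$ restrictions to $V$.
\end{lemma}
\bew We encode the restriction by a binary string. Call a cube of side $L_j$
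{\em near} if there is a defect within $C_1L_j$ of it. Starting with the $l$
given cubes, record for each cube whether it is near. If it is not, record its
pattern, which takes $C(j+1)$ bits by Proposition~\ref{repair}(iii). If it is
near and $j>0$, divide it into $Q^d$ cubes and treat these in turn. If it is
near and $j=0$, record its pattern, which takes $C$ bits.

By Lemma~\ref{sparse} we meet at most $C2^{-j}n$ near cubes of side $L_j$. So
the length of the string is at most
$$C(k+1)l+\sum_{j\leq k}C(j+1)2^{-j}n.$$
The series converges, and the result follows.\qed

Let $I$ be a $k$-island of a configuration, with anchor $u$. By
Proposition~\ref{repair}(i) we can change the tiles in $B(u,\rho_k)$ so that
the defects in $I$ disappear and no others appear. By
Proposition~\ref{repair}(ii), applied with $r=\rho_k$, there is only one way
to do so. The balls belonging to different $k$-islands are far apart, so all
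these repairs can be made at once.

Given $x$, put $x_0=x$ and let $x_{k+1}$ be the result of repairing all
$k$-islands of $x_k$. The map $x_k\mapsto x_{k+1}$ commutes with translations,
and $x_{k+1}(v)$ depends only on the restriction of $x_k$ to
$B(v,L_{k+1}/2)$. The defects removed are more than $D_k$ from those which
remain, so no new $j$-island with $j\leq k$ is created. By induction, $x_k$ is
$k$-reduced.

We also need to reverse this step. If $\gamma$ is a pattern on $B(u,\rho_k)$,
write $z^\gamma$ for the configuration $z$ overwritten by $\gamma$. We call
$\gamma$ an {\em excitation of $z$ at $u$} if $E(z^\gamma)=E(z)\cup I$, where
$I$ is a non-empty $k$-reduced set of diameter at most $L_k$, with anchor $u$,
at distance more than $D_k$ from $E(z)$. A {\em decoration} $\omega$ of $z$
assigns to each site $u$ either $\omega_u=\emptyset$ or an excitation at $u$,
in such a way that the corresponding sets $I$ are more than $D_k$ apart.
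Inserting them all gives a configuration $z^\omega$.

\begin{lemma}\label{fibre}
If $z$ is $(k+1)$-reduced, then $\omega\mapsto z^\omega$ is a bijection from
the decorations of $z$ to the $k$-reduced configurations whose repair at scale
$k$ is $z$.
\end{lemma}
\bew The set $E(z^\omega)$ is made of the pieces $E(z)$ and $I$, which are
more than $D_k$ apart. For $j\leq k$, a $j$-island of the union is the same
thing as a $j$-island of one of the pieces. So $z^\omega$ is $k$-reduced and
its $k$-islands are exactly the sets $I$. Thus $z^\omega$ determines $\omega$,
and its repair is $z$ by uniqueness. Conversely, the $k$-islands of a
$k$-reduced configuration are themselves $k$-reduced, and so the patterns
erased in repairing them form a decoration.\qed

\subsection{Effective energies}

In this subsection all configurations are $P$-periodic. We write $\var_rF$ for
the greatest value of $|F(z)-F(z')|$ when $z$ and $z'$ agree on $B(0,r)$.

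Put $F_0=\beta(h_0+\tilde g)$. This function has radius $L_0$, and by
(\ref{small}) it lies between $\beta/4$ and $(d+1)\beta$ whenever $0$ is a
defect. By Proposition~\ref{energy}, the weights of $\nu_P$ are proportional
to $\exp(-\sum_{u\in E(x)}F_0(\tau_ux))$. We show that the law of $x_k$ has
almost the same form.

\begin{proposition}\label{rg}
Let $\beta$ be sufficiently large and let $x$ have law $\nu_P$. For each $k$
with $P>10L_{k+1}$ there is a function $F_k$ with the following properties.
\begin{description}
\item[{\rm (i)}] The law of $x_k$ gives each $k$-reduced configuration $z$ a
weight proportional to $e^{-U_k(z)}$, where
$U_k(z)=\sum_{u\in E(z)}F_k(\tau_uz)$.
\item[{\rm (ii)}] $\|F_k-F_0\|\leq1-2^{-k}$, and for all $r\geq0$
$$\var_r(F_k-F_0)\leq(1-2^{-k})(1+r)^{-d-1}e^{-r/L_k}.$$
\item[{\rm (iii)}] Given $x_{k+1}$, the probability that $l$ specified sites
are all anchors of $k$-islands of $x_k$ is at most $\epsilon_k^{\,l}$.
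\end{description}
\end{proposition}
\bew We know (i) and (ii) for $k=0$. Assuming them for $k$, we prove (iii) for
$k$, and then (i) and (ii) for $k+1$.

{\em Step 1: the weight of an excitation.} Let $z$ be any configuration and
$\gamma$ a pattern on $B(u,\rho_k)$. Put
$\lambda(\gamma,z)=\exp(U_k(z)-U_k(z^\gamma))$ if $\gamma$ is an excitation of
$z$ at $u$, and $\lambda(\gamma,z)=0$ otherwise. In the first case
\begin{equation}\label{delta}
U_k(z^\gamma)-U_k(z)=\sum_{v\in I}F_k(\tau_vz^\gamma)
+\sum_{v\in E(z)}\big(F_k(\tau_vz^\gamma)-F_k(\tau_vz)\big).
\end{equation}
If $v\in E(z)$ then $|v-u|>D_k$, and $z^\gamma$ agrees with $z$ on
$B(v,|v-u|/2)$. By (ii), the term of the second sum indexed by $v$ has
absolute value at most
\begin{equation}\label{far}
(1+|v-u|/2)^{-d-1}e^{-|v-u|/(2L_k)}.
\end{equation}
These numbers have bounded sum, and so
$\lambda(\gamma,z)\leq Ce^{-(\beta/4-1)|I|}$.

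By Lemma~\ref{sparse} we have $|I|\geq2^k\geq k+1$. The ball $B(u,\rho_k)$ is
covered by a bounded number of cubes of side $L_k$, and the defects of $z$ are
more than $\rho_k$ from these cubes. So Lemma~\ref{count} shows that there are
at most $e^{Cn}$ excitations at $u$ with $|I|=n$. For large $\beta$ it follows
that
\begin{equation}\label{act}
\sum_\gamma\lambda(\gamma,z)\leq\epsilon_k.
\end{equation}

We claim also that if $z$ and $z'$ agree on $B(u,r)$, then
\begin{equation}\label{lip}
\sum_\gamma|\lambda(\gamma,z)-\lambda(\gamma,z')|
\leq C\epsilon_ke^{-r/(4L_k)}.
\end{equation}
For $r\leq2L_{k+1}$ this follows from (\ref{act}). For larger $r$ the two
configurations have the same excitations at $u$. Compare the two expressions
(\ref{delta}). The terms with $|v-u|\leq r/2$ have the same indices in both,
and by (ii) their sums differ by at most
$Cr^d(1+r/2)^{-d-1}e^{-r/(2L_k)}$. By (\ref{far}), the other terms contribute
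at most $Ce^{-r/(4L_k)}$ to either. So the logarithms of the two weights
differ by at most $Ce^{-r/(4L_k)}$, and (\ref{lip}) follows from (\ref{act}).

{\em Step 2: decorations.} For $0<\alpha\leq1$, give a decoration $\omega$ of
$z$ the weight
$$\alpha^{|\omega|}\exp(U_k(z)-U_k(z^\omega)),$$
where $|\omega|$ is its number of excitations. Let $\Xi_\alpha(z)$ be the sum
of the weights and $\mathbb{P}_{z,\alpha}$ the associated probability measure.

Given all $\omega_v$ with $v\neq u$, let $\hat z$ be obtained by inserting
them into $z$. The patterns permitted at $u$ are exactly the excitations of
$\hat z$ at $u$. So the conditional law of $\omega_u$ gives weight $1$ to
$\emptyset$ and weight $\alpha\lambda(\gamma,\hat z)$ to $\gamma$. By
(\ref{act}), the conditional probability that $\omega_u\neq\emptyset$ is at
most $\alpha\epsilon_k$.

By (i) and Lemma~\ref{fibre}, the law of $x_k$ given $x_{k+1}=z$ is that of
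$z^\omega$ under $\mathbb{P}_{z,1}$. This proves (iii). It also shows that the
law of $x_{k+1}$ is proportional to $e^{-U_k}\Xi_1$.

Since $\Xi_\alpha\to1$ as $\alpha\to0$, integrating the derivative of
$\log\Xi_\alpha$ gives
\begin{equation}\label{psi}
\log\Xi_1(z)=\sum_{u\in\Lambda_P}\psi(\tau_uz),\qquad
\psi(z)=\int_0^1\mathbb{P}_{z,\alpha}(\omega_0\neq\emptyset)\,
\frac{d\alpha}{\alpha}.
\end{equation}
Here $0\leq\psi\leq\epsilon_k$.

{\em Step 3: $\psi$ is nearly local.} We use the coupling argument which
underlies Dobrushin's uniqueness theorem. Let $z$ and $z'$ agree on $B(0,r)$.
Consider the Markov chain on pairs of decorations which picks a site uniformly
and resamples both decorations there, using an optimal coupling of the two
conditional laws. It preserves the compact convex set of couplings of
$\mathbb{P}_{z,\alpha}$ and $\mathbb{P}_{z',\alpha}$, and so it fixes one of
them. In this coupling let $\delta_u$ be the probability that
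$\omega_u\neq\omega'_u$.

By stationarity, $\delta_u$ is the mean total variation distance between the
conditional laws at $u$. That distance is at most
$\alpha\sum_\gamma|\lambda(\gamma,\hat z)-\lambda(\gamma,\hat z')|$. Now
$\hat z$ and $\hat z'$ can differ only outside $B(0,r)$, or within $\rho_k$ of
a site $v$ with $\omega_v\neq\omega'_v$. Put $r_u=\max(r-|u|,0)$. Then
(\ref{lip}) gives
$$\delta_u\leq C\alpha\epsilon_k\Big(e^{-r_u/(4L_k)}
+\sum_ve^{-|u-v|/(4L_k)}\delta_v\Big).$$

Let $\Delta=\max_u\delta_ue^{r_u/(8L_k)}$. Since $r_u\leq r_v+|u-v|$, we
obtain $\Delta\leq C\alpha\epsilon_k(1+L_k^d\Delta)$. For large $\beta$ this
implies $\Delta\leq C\alpha\epsilon_k$. Taking $u=0$ and integrating over
$\alpha$, we conclude that
\begin{equation}\label{varpsi}
\var_r\psi\leq C\epsilon_ke^{-r/(8L_k)}.
\end{equation}

{\em Step 4: moving $\psi$ to the defects.} Approximate $\psi$ by placing one
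fixed tile at all sites of the torus outside $B(0,r)$, and take successive
differences in $r$. By (\ref{varpsi}) this expresses $\psi$ as a finite sum
$\sum_{r\geq1}\psi_r$, where $\psi_r$ has radius $r$ and
$\|\psi_r\|\leq C\epsilon_ke^{-r/(8L_k)}$. We give $\psi_r$ the value zero on
those patterns on $B(0,r)\subseteq\Z^d$ which have no $P$-periodic extension.
Apply Proposition~\ref{energy} to each $\psi_r$, and put
$$G=\sum_r\tilde\psi_r,\qquad F_{k+1}=F_k-G.$$
By (\ref{psi}), the functions $e^{-U_k}\Xi_1$ and $e^{-U_{k+1}}$ are
proportional. This is (i) for $k+1$.

We have $\|\tilde\psi_r\|\leq C\epsilon_kr^de^{-r/(8L_k)}$, so that
$\|G\|\leq C\epsilon_kL_k^{d+1}$. Only the terms with $C_2r>R$ contribute to
$\var_RG$. Using $Q\geq32C_2$ we find
$$\var_RG\leq C\epsilon_kL_k^{d+1}e^{-R/(16C_2L_k)}
\leq C\epsilon_kL_k^{2d+2}(1+R)^{-d-1}e^{-R/L_{k+1}}.$$
For large $\beta$ we have $C\epsilon_kL_k^{2d+2}\leq2^{-k-1}$ for every $k$.
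This gives (ii) for $k+1$.\qed

\subsection{The states at low temperature}

Let $\beta$ be large and let $\mu$ be any translation-invariant Gibbs state.
Write $A_k(u)$ for the event that $u$ is the anchor of a $k$-island of $x_k$.

\begin{lemma}\label{inf}
\begin{description}
\item[{\rm (i)}] $\mu(A_k(u)\mid x_{k+1})\leq2\epsilon_k$ almost surely.
\item[{\rm (ii)}] $\mu(0\in E(x_k))\to0$ as $k\to\infty$.
\end{description}
\end{lemma}
\bew (i) We may take $u=0$. Let $Y$ be an event depending on finitely many
sites, and define the local function
$f(x)=1_Y(x_{k+1})(1_{A_k(0)}(x)-2\epsilon_k)$. On a torus, condition on
$x_{k+1}$ and let $W$ be the set of sites $v$ with $\tau_vx_{k+1}\in Y$. By
Proposition~\ref{rg}(iii), the conditional mean of
$$\prod_{v\in W}\exp1_{A_k(v)}=\prod_{v\in W}\big(1+(e-1)1_{A_k(v)}\big)$$
is at most $(1+2\epsilon_k)^{|W|}\leq e^{2\epsilon_k|W|}$. Hence
$\nu_P(\exp\sum_vf\circ\tau_v)\leq1$, and Lemma~\ref{transfer} gives
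$\mu(f)\leq0$. Since $Y$ was arbitrary, (i) follows.

(ii) Let $P$ be a large multiple of $L_k$. By Proposition~\ref{rg}(i),
$$\nu_P\big(e^{|E(x_k)|}\big)
=\frac{\sum_ze^{|E(z)|-U_k(z)}}{\sum_ze^{-U_k(z)}},$$
where $z$ runs over the $k$-reduced periodic configurations. We have
$U_k(z)\geq(\beta/4-1)|E(z)|$. So Lemma~\ref{count}, applied to the whole
torus, bounds the numerator by $2\exp(C(k+1)(P/L_k)^d)$.

For the denominator, extend a cube of side $P$ from a tiling periodically, and
repair it at the scales below $k$. The result is $k$-reduced and has at most
$CP^{d-1}$ defects. So the denominator is at least $\exp(-C\beta P^{d-1})$.
Lemma~\ref{transfer} now gives $\mu(0\in E(x_k))\leq C(k+1)L_k^{-d}$.\qed

\begin{lemma}\label{limit}
Almost surely the configurations $x_k$ converge to a tiling $\pi(x)$. On a set
of full measure which is invariant under translations and finite changes,
$\pi$ is a tail map commuting with translations.
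\end{lemma}
\bew Call $x$ {\em good} if, for all large $k$, the configuration $x_k$ has no
defect in $B(0,L_{k+1})$. For such $k$ the configurations $x_k$ and $x_{k+1}$
agree on $B(0,L_k)$. So if $x$ is good, the $x_k$ converge to a tiling.

The sets $E(x_k)$ decrease. By Lemma~\ref{inf}(ii), almost surely every defect
is removed at some scale. A defect of $x_k$ in $B(0,L_{k+1})$ then forces an
event $A_j(u)$ with $j\geq k$ and $|u|\leq2L_{j+1}$. By Lemma~\ref{inf}(i)
these events have summable probabilities. The Borel--Cantelli lemma shows that
almost every $x$ is good. Hence the set of configurations which remain good
under all translations and finite changes has full measure. On this set $\pi$
commutes with translations.

Suppose that $x$ and $x'$ are good and differ at finitely many sites. The
repair at scale $j$ has range at most $L_{j+1}/2$. So for large $k$ the
configurations $x_k$ and $x'_k$ agree outside $B(0,L_k)$, and neither has a
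defect in $B(0,L_{k+1})$. They are equal by Proposition~\ref{repair}(ii).
Thus $\pi(x)=\pi(x')$.\qed

We can now prove the main result of the paper. Recall that $m$ is the
invariant measure on the set of tilings.

\begin{theorem}\label{main}
Let $d\geq2$ and let $\Sigma$ be the tile set of Section~3. For each
$r_0\geq1$ there is a number $\beta_0$ such that the following hold whenever
$\beta\geq\beta_0$, the function $g$ has radius $r_0$ and satisfies
{\rm (\ref{small})}, and $\mu$ is a translation-invariant Gibbs state for
$h_0+g$ at inverse temperature $\beta$.
\begin{description}
\item[{\rm (i)}] There is a decomposition $\mu=\int\mu_\T\,dm(\T)$ into
mutually singular Gibbs states such that, for almost every tiling $\T$,
$$\mu_\T\big(x(u)\neq\T(u)\big)\leq e^{-\beta/6}
\quad\mbox{for all }u\in\Z^d.$$
\item[{\rm (ii)}] For almost every $\T$ the state $\mu_\T$ has no non-zero
period. The set of sites at which a given tile has probability greater than
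$1/2$ is either empty or a regular model set.
\item[{\rm (iii)}] For some tile, the diffraction measure has infinitely many
Bragg peaks in $\Z[1/N]^d/\Z^d$.
\end{description}
Moreover, no pure phase is invariant under a subgroup of finite index in
$\Z^d$.
\end{theorem}
\bew (i) The law of $\pi(x)$ is an invariant measure on tilings, and so is $m$
by Proposition~\ref{model}. Let $\mu_\T$ be the conditional measure given
$\pi(x)=\T$. These measures are mutually singular, and they are Gibbs states
because $\pi$ is a tail map. If $x(u)\neq\pi(x)(u)$ then some event $A_k(v)$
with $|v-u|\leq\rho_k$ occurs. Since $\pi(x)$ is a function of $x_{k+1}$,
Lemma~\ref{inf}(i) gives
$$\mu_\T\big(x(u)\neq\T(u)\big)\leq\sum_k2(2\rho_k+1)^d\epsilon_k.$$
This is at most $e^{-\beta/6}<1/2$ for large $\beta$.

(ii) By (i), the set in question for the tile $t$ is $\T^{-1}(t)$. In
particular a period of $\mu_\T$ is a period of $\T$. Both assertions now
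follow from Proposition~\ref{model}.

(iii) Put $f_t(\T)=\mu_\T(x(0)=t)$. Then $f_t\circ\pi$ is the orthogonal
projection of the indicator of $\{x(0)=t\}$ onto a translation-invariant
subspace of $L^2(\mu)$. So the diffraction measure of $t$ dominates the
spectral measure of $f_t$. By Proposition~\ref{model} we may regard $f_t$ as a
function on $H$, whose dual group is $\Z[1/N]^d/\Z^d$. Each of its non-zero
Fourier coefficients thus gives a Bragg peak.

If there were only finitely many for every $t$, all the functions $f_t$ would
be invariant under some $N^j\Z^d$. But they determine $\T(0)$, by (i). Almost
every tiling would then be periodic, which is impossible.

Finally, suppose that a pure phase $\mu'$ has only finitely many translates.
Their average is a translation-invariant Gibbs state, so Lemma~\ref{limit}
holds $\mu'$-almost surely. The tail map $\pi$ is $\mu'$-almost surely equal
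to a single tiling. This tiling has all the periods of $\mu'$, contrary to
Proposition~\ref{model}.\qed

Taking $r_0=1$, we see that the conclusions hold for a non-empty open set of
nearest-neighbour pair interactions and chemical potentials. No symmetry other
than translation invariance is assumed, and no parameter has to be tuned.\\

\noindent
{\bf Remark} The tile set is very large, and our model sets have a profinite
internal space, like those of the chair tiling. The theorem does not say
whether a model set with Euclidean internal space, such as the vertex set of a
Penrose tiling, can be stable in the same sense. Up to Lemma~\ref{limit},
however, Section~4 uses only the existence of tilings and
Propositions~\ref{repair} and~\ref{energy}. It therefore applies to any tile
set with these properties.

\end{document}
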